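\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Frustration-free Hamiltonians with non-zero Hall conductance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct finite range frustration-free Hamiltonians on two-dimensional tori, with a fixed number of fermion modes per site, which have a unique ground state and a uniform gap and belong to the phase of a Chern insulator. In the thermodynamic limit they give a frustration-free interaction with a gapped ground state of Hall conductance $\pm1/2\pi$. This disproves the conjecture that gapped frustration-free Hamiltonians of finite range cannot be chiral. The Hamiltonians are interacting and are not translation invariant.
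\end{abstract}

\section{Introduction}

A Hamiltonian is frustration-free if its ground state minimizes each local term. Most gapped lattice models that can be analyzed rigorously are of this kind, and so are the models covered by the general stability theorems \cite{MZ,NSY3}. It is therefore natural to ask which gapped phases contain a frustration-free Hamiltonian with terms of finite range and sites of finite dimension.

The quantum Hall phases have been expected not to. The Hall conductance vanishes for commuting projector Hamiltonians \cite{KF,ZLB}. For periodic free fermions, neither an exactly flat band of a finite range Hamiltonian \cite{CMST} nor a tensor network state with a gapped finite range parent Hamiltonian \cite{DR} can carry a Chern number. Bachmann, Du and Fraas \cite{BDF} recently proved that frustration-free models of free fermions have zero Hall conductance. Lemm and Mozgunov \cite{LM} showed that the gap of an open frustration-free system cannot close at the rate $1/L$ of a linear edge mode. The known constructions with non-zero Hall conductance use terms of infinite range \cite{Ki,KM,SPW} or sites of infinite dimension \cite{DW}. On such evidence, Sengoku, Po and Watanabe \cite{SPW} conjectured that no gapped frustration-free Hamiltonian with terms of finite range realizes a chiral phase.

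In this paper we show that the conjecture is false. We start from a Chern insulator whose annihilation operators have Gaussian tails. Ancillas add up these tails exactly, one length scale after another, by a process with local rules. The ground state is a superposition of all intermediate stages of the process, in which the large scales are very rare.

The main difficulty is the gap. Finitely many ancillas per site cannot hold arbitrarily many processes, so the processes have to wait for each other, and a large region can be jammed at an energy cost of order one. We thus have no control of the Hamiltonians in boxes, and the usual methods for frustration-free systems do not apply. We work instead on the whole torus and, like Moon and Ogata \cite{MO} in infinite volume, ask for no gap in boxes. A spectral filter, going back to \cite{HW,BMNS}, turns a path of auxiliary gapped Hamiltonians into a quasi-local automorphism that maps our state to a Fock vacuum. This automorphism identifies the phase. It also makes our Hamiltonian nearly diagonal, which reduces the gap to a statement about waiting lines.

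Several other ingredients are borrowed. The Gaussian kernel is of the type found in \cite{Bo,KM}. Superpositions of the stages of a computation come from \cite{KSV}, hierarchical machines on a lattice from \cite{Ga}, and the prevention of deadlock by ordering resources from \cite{DS}. The exponential form of the ground state is that of \cite{KT}, and (\ref{bochner}) is a fermionic version of an identity used in \cite{HS}. Section~\ref{sec:main} is inspired by the Poincar\'e inequalities for kinetically constrained models \cite{MT}.

We now fix the setting. Distances on $\Z^2$ and on $\T_L=(\Z/L\Z)^2$ are taken in the maximum norm. Each site carries $d$ fermion modes of charge $0$, $1$ or $-1$, and $\A$ is the algebra they generate. An operator is \emph{neutral} if it commutes with the total charge. An \emph{interaction of range $R$} is a family of even neutral operators $0\le h_x\le1$, with $h_x$ supported within distance $R$ of $x$. We write $H=\sum_xh_x$. The interaction is \emph{frustration-free} if some state $\varphi$ vanishes on every $h_x$. On $\Z^2$, such a state has \emph{bulk gap} $\gamma$ if
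\begin{equation}\label{bulk}
\varphi(A^*[H,A])\ge\gamma\big(\varphi(A^*A)-|\varphi(A)|^2\big)\quad\text{for all local }A.
\end{equation}
Equivalently, its GNS Hamiltonian has a one-dimensional kernel and no spectrum in $(0,\gamma)$.

For a gapped ground state of a neutral short range Hamiltonian on $\Z^2$, the Kubo formula defines the Hall conductance $\sigma(\varphi)$. We use two facts about it. It depends only on the state, and it is invariant under automorphisms generated by time-dependent even neutral interactions that decay faster than any power \cite{KS}. For a band insulator, $2\pi\sigma$ is the Chern number of the Fermi projection \cite{TKNN}.

Two modes $c_{x,0},c_{x,1}$ of charge $1$ at each site are called \emph{physical}, and the others \emph{ancillas}. Put $q=e^{-\pi/4}$ and let $G$ be the convolution operator on $\ell^2(\Z^2;\mathbb C^2)$ with kernel
\begin{equation}\label{G}
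G_{jj'}(u)=i^{\,u_2(2u_1+j+j')}\,q^{(2u_1+j-j')^2+u_2^2},\qquad j,j'\in\{0,1\}.
\end{equation}
The projection $P$ onto its range has Chern number $\pm1$ (Lemma~\ref{band}). On $\T_L$ we use the periodized kernels. The \emph{reference state} $\varphi_0$ is the state in which the range of $P$ is filled and all other modes are empty. It is the ground state of the Chern insulator $H_{\rm ref}=c^*(1-2P)c+N_{\rm anc}$, where $N_{\rm anc}$ counts the ancilla particles.

Our main result is the following.

\begin{thm}\label{main}
There are $d,R\in\mathbb N$ and $\gamma>0$, and for all large $N$ an interaction $(h^L_x)$ of range $R$ on $\T_L$, $L=3\cdot2^{10N}$, with the following properties.
\begin{enumerate}
\item[(i)] The kernel of $H_L=\sum_xh_x^L$ is one-dimensional, and $H_L$ has no spectrum in $(0,\gamma)$.
\item[(ii)] $H_L$ is connected to $H_{\rm ref}$ by a piecewise smooth path of neutral Hamiltonians with a unique ground state and a gap at least $\gamma$. Their interactions decay exponentially, uniformly in $L$.
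\item[(iii)] For each $x\in\Z^2$, the term $h_x^L$ is independent of $L$ for large $L$. The ground states converge to a state $\varphi$ which vanishes on all the limiting terms, has bulk gap $\gamma$, and satisfies $2\pi\sigma(\varphi)=\pm1$.
\end{enumerate}
\end{thm}

Stacking copies and reflecting the lattice gives every integer Hall conductance.

\begin{cor}\label{cor}
\end{cor}
\vspace{-2.2em}
\begin{rem}
The interaction is not periodic, and $d$ and $R$ are very large. We do not claim local topological order, stability of the gap under perturbations, or uniqueness of the zero-energy state on $\Z^2$. The theorem leaves open the versions of the conjecture that assume one of these properties or translation invariance.
\end{rem}

Section~\ref{sec:main} derives Theorem~\ref{main} from a lemma and a proposition, which are proved in the two sections after it.

\section{Proof of Theorem \ref{main}}\label{sec:main}

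Put $B=2^{10}$ and $L_n=B^n$. Let $n_0$ be large, $N>n_0$ and $L=3L_N$. The positive constants $C,C_p,K,\kappa$ do not depend on $n_0$, $N$ or on any level $n$, and $C,C_p,\kappa$ may change from line to line. A \emph{block of level $n$} is a translate of $[0,L_n)^2$ by $L_n\Z^2$.

For $\xi=(x,j,\tau)$ with $\tau=\pm$, define
\[
a_{x,j,+}=(G^\perp c)_{x,j},\qquad a_{x,j,-}=(Gc)^*_{x,j},
\]
where $G^\perp$ is the operator of Lemma~\ref{band}. These operators annihilate the reference state. For the proof only, we add a second copy $c'$ of the physical modes and set
\[
b_{x,j,+}=\big((1-P)c+Pc'\big)_{x,j},\qquad b_{x,j,-}=\big(Pc+(1-P)c'\big)^*_{x,j}.
\]
Together with the ancilla annihilators, they form a canonical system of modes $b_\iota$. Its vacuum $\Omega$ restricts to $\varphi_0$ on $\A$. By Lemma~\ref{band},
\begin{equation}\label{ba}
b_{x,j,\tau}=\sum_{x'}k_\tau(x-x')\,a_{x',j,\tau}+a'_{x,j,\tau},\qquad |k_\tau(u)|\le Ce^{-\kappa|u|},
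\end{equation}
where $a'_\xi$ involves only $c'$ and annihilates $\Omega$. Each $c_{x,j}$ is an exponentially decaying combination of the $b_\xi$ and $b_\xi^*$.

A \emph{configuration} $\Gamma$ is a set of occupied modes $b_\iota$. The configurations label an orthonormal basis, and we identify functions of $\Gamma$ with diagonal operators. Every mode has a site and a \emph{level}. The $b_\xi$ have level $n_0-1$, and the ancillas have levels in $[n_0,N]$. We also place the modes in $\T_L\times\mathbb N$, giving the $b_\xi$ height $0$ and the ancillas of level $n$ height $L_n$. For a set $Z$ of modes, $b_Z^*$ is the product of their creation operators, and $\rho_x(Z)$ is their largest distance from $(x,0)$.

A block $\beta$ of level $n$ is \emph{occupied} in $\Gamma$ if it contains the site of an occupied mode of level $n$. It is \emph{exposed} if, in addition, no mode of level $n+1$ within distance $KL_n$ of $\beta$ is occupied. Let $\Pi_x$ be the projection onto the configurations with no occupied mode of level $n_0$ within distance $3L_{n_0}$ of $x$.

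The next lemma lists all that we need from the construction.

\begin{lem}\label{pre}
There is $K\ge10B$ such that, for large $n_0$ and all $N>n_0$, we can choose at most $C$ ancillas per site, operators $R_t$ $(t\in\mathcal T)$, $R_\xi$ and $X_x$ in $\A$, and for each block $\beta$ a possibly empty set $D_\beta$ of modes of the same level, with the following properties.
\begin{enumerate}
\item Each $t$ has a site and a level $n(t)\ge n_0$, with at most $C$ indices per site. The operators $R_t$ and $R_\xi$ have norm at most $C$ and are supported within distance $CL_{n_0}$ of their sites. Each $R_t$ is even and neutral and involves no ancilla of level outside $[n(t)-2,n(t)+2]$. Each $R_\xi$ is odd, has a definite charge, and involves only ancillas of level $n_0$.
\item $R_t=\chi_t-M_t$, where $\norm{M_t}\le C\exp(-\kappa L_{n(t)}^{1/4})$ and $\chi_t$ is a diagonal projection on the ancillas in the support of $R_t$, with $\chi_t\Omega=0$. If the site of $\xi$ is within distance $L_{n_0}$ of $x$, then $\norm{\Pi_x(R_\xi-a_\xi)}\le e^{-L_{n_0}}$.
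\item Each $X_x$ is even and neutral, and
\begin{equation}\label{Xb}
X_x=\sum_Z\zeta_{x,Z}\,b_Z^*,\qquad \sum_Z|\zeta_{x,Z}|\,e^{\kappa\rho_x(Z)}\le\delta:=e^{-L_{n_0}}.
\end{equation}
\item With $X=\sum_xX_x$, all $R_t$ and $R_\xi$ annihilate $\Psi=e^X\Omega$.
\item Let $\beta$ be a block of level $k\ge n_0$ which is exposed in $\Gamma$, or for which $\Gamma$ meets $D_\beta$. Suppose that $\Gamma$ meets no $D_{\beta'}$ with $\beta'$ of level $k-1$ within distance $KL_k$ of $\beta$. Then $\chi_t(\Gamma)=1$ for some $t$ within distance $KL_k$ of $\beta$ with $|n(t)-k|\le2$.
\item Fix $n_0$ and $x$ and let $N\to\infty$. The operators $R_t,R_\xi$ with site $x$ are eventually constant, and $X_x$ converges in norm.
\end{enumerate}
\end{lem}

Lemma~\ref{pre} is proved in Section~\ref{sec:tech}. The automorphism is provided by the following proposition, proved in Section~\ref{sec:flow}.

\begin{prop}\label{flow}
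Let $X$ be as in Lemma~\ref{pre} and let $n_0$ be large. There is a smooth path of neutral Hamiltonians in $\A$, with exponentially decaying interactions and gap at least $1/2$, which starts at $H_{\rm ref}$ up to a constant and ends at a Hamiltonian with unique ground state $\Psi$. There is an even unitary $U\in\A$ with $U\Omega\in\mathbb C\Psi$ such that $\alpha(A)=U^*AU$ satisfies the following. If $A$ is even and supported in a set $S$ of modes of height at least $z$, then for every $p$ and $r\ge1$,
\begin{align}
\norm{\alpha(A)-A}&\le C_p\,\delta\,|S|\,(1+z)^{-p}\norm A,\label{Q1}\\
\norm{\alpha(A)-A_r}&\le C_p\,|S|\,r^{-p}\norm A,\label{Q2}
\end{align}
for some even $A_r$ supported within distance $r$ of $S$ in $\T_L\times\mathbb N$. As $N\to\infty$, $\alpha$ converges on local observables to an automorphism generated by an even neutral interaction that decays faster than any power.
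\end{prop}

We turn to the proof of the theorem. Let
\[
H=\sum_tR_t^*R_t+\sum_\xi R_\xi^*R_\xi .
\]
After grouping the terms by sites and dividing by a constant, this is an interaction of range $CL_{n_0}$, and $H\Psi=0$. We shall show that for large $n_0$
\begin{equation}\label{goal}
\operatorname{dist}(\psi,\mathbb C\Psi)^2\le C\langle\psi,H\psi\rangle
\end{equation}
whenever $a'_\xi\psi=0$ for all $\xi$. These vectors form a copy of the Fock space of $\A$, so (\ref{goal}) gives (i).

\paragraph{Nearly diagonal form.}
For $t\in\mathcal T$ put $Q_t=R_t$. We add the $\xi=(x,j,\tau)$ to the index set, with $n(\xi)=n_0-1$ and
\[
Q_\xi=\Pi_xb_\xi^*\Big(a'_\xi+\sum_{|x'-x|\le L_{n_0}}k_\tau(x-x')R_{x',j,\tau}\Big),\qquad \chi_\xi=\Pi_xb_\xi^*b_\xi .
\]
In the rest of this section $t$ runs over the enlarged set. We have $Q_t\Psi=0$, and since $k_\tau$ is summable,
\begin{equation}\label{QH}
\sum_t\norm{Q_t\psi}^2\le C\langle\psi,H\psi\rangle .
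\end{equation}
By (\ref{ba}) and property 2, $\norm{Q_\xi-\chi_\xi}\le Ce^{-\kappa L_{n_0}}$. The even operators $E_t=\alpha(Q_t)-\chi_t$ annihilate $\Omega$. Property 2 and (\ref{Q1}), applied to $\chi_t$, give $\norm{E_t}\le C_pL_{n(t)}^{-p}$ for every $p$.

For $m\ge n(t)$, let $\mathsf B_{t,m}$ be the set of modes of level at most $m$ whose sites are within distance $L_m$ of that of $t$. There is an even operator $E_t^{(m)}$ supported in $\mathsf B_{t,m}$ with $\norm{E_t-E_t^{(m)}}\le C_pL_m^{-p}$. Indeed, we can take $0$ if $m\le n(t)+C$, and otherwise use (\ref{Q2}) and the exponential localization of the physical operators. Multiply $E_t^{(m)}$ on the right by the projection onto the configurations that meet $\mathsf B_{t,m}$. This changes it by $\norm{E_t^{(m)}\Omega}\le C_pL_m^{-p}$ in norm. Taking differences, we obtain
\begin{equation}\label{Edec}
E_t=\sum_{m\ge n(t)}E_{t,m},\qquad \norm{E_{t,m}}\le C_pL_m^{-p},
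\end{equation}
where $E_{t,m}$ is even, is supported in $\mathsf B_{t,m}$, and kills every configuration disjoint from $\mathsf B_{t,m}$.

\paragraph{Choice of the active terms.}
Give a block of level $n$ the mass $L_n^\nu$, and let $F(\Gamma)$ be the total mass of the occupied blocks. An occupied block of level $n+1$ prevents at most $C$ blocks of level $n$ from being exposed. Fix $\nu\ge3$ with $CB^{-\nu}\le1/2$. The exposed blocks then have total mass at least $F(\Gamma)/2$.

Let $\beta$ be exposed and of level $n$. Starting from $\beta_n=\beta$, define $\beta_{k-1}$ to be the first block of level $k-1$, in a fixed order, that lies within distance $KL_k$ of $\beta_k$ and for which $\Gamma$ meets $D_{\beta_{k-1}}$. Stop at $\beta_k$ when there is no such block. If $n\ge n_0$, property 5 gives an index $t(\beta,\Gamma)$ within distance $KL_k$ of $\beta_k$, of level within $2$ of $k$, with $\chi_t(\Gamma)=1$. If $n=n_0-1$, let $t(\beta,\Gamma)$ be an occupied mode $\xi$ in $\beta$. Then $\chi_\xi(\Gamma)=1$, because $K\ge10B$.

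Let $f_t(\Gamma)$ be the total mass of the exposed blocks with $t(\beta,\Gamma)=t$. Set $\theta_t=f_t/F$, with $\theta_t(\emptyset)=0$. Then
\begin{equation}\label{theta}
0\le\theta_t\le\chi_t,\qquad \sum_t\theta_t(\Gamma)\ge\tfrac12\quad(\Gamma\ne\emptyset).
\end{equation}

\begin{lem}\label{count}
Let $\bar\theta_{t,m}(\Gamma')$ be the maximum of $\theta_t(\Gamma)$ over all $\Gamma$ that agree with $\Gamma'$ outside $\mathsf B_{t,m}$, if $\Gamma'$ meets $\mathsf B_{t,m}$, and $0$ otherwise. Then
\[
\sum_{t:\,n(t)\le m}\bar\theta_{t,m}(\Gamma')\le CL_m^{2\nu+2}.
\]
\end{lem}

\begin{proof}
The blocks of level at most $m+2$ within distance $CL_m$ of a site have total mass at most $CL_m^\nu$. Hence $F(\Gamma')\le F(\Gamma)+CL_m^\nu\le CL_m^\nu F(\Gamma)$ for every non-empty $\Gamma$ in the maximum. It therefore suffices to bound the sum of the maxima of $f_t(\Gamma)$ by $CL_m^{\nu+2}F(\Gamma')$.

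The exposed blocks of level at most $m+2$ that contribute to $f_t(\Gamma)$ lie within distance $CL_m$ of $t$, so they contribute at most $CL_m^\nu$. If $\Gamma'$ meets $\mathsf B_{t,m}$, then $t$ is within distance $L_m$ of a block of level at most $m$ that is occupied in $\Gamma'$. There are at most $CL_m^2F(\Gamma')$ such $t$.

The configurations $\Gamma$ and $\Gamma'$ agree on all levels above $m$. So they have the same exposed blocks of level greater than $m+2$, and the chains starting from these blocks agree down to level $m+2$. If such a block contributes to $f_t(\Gamma)$, its chain reaches level $m+2$, and $t$ is within distance $CL_m$ of $\beta_{m+2}$. As $\beta_{m+2}$ is determined by $\Gamma'$, the block contributes for at most $CL_m^2$ indices $t$. The total contribution of these blocks is at most $CL_m^2F(\Gamma')$.
\end{proof}

\paragraph{The gap.}
Let $\tilde\psi=U^*\psi$, and let $\tilde\psi_\perp$ be its component orthogonal to $\Omega$. Then $\norm{\tilde\psi_\perp}=\operatorname{dist}(\psi,\mathbb C\Psi)$. The operator $E_{t,m}$ does not change the configuration outside $\mathsf B_{t,m}$, and it kills the configurations disjoint from that set. Hence
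\[
\norm{\theta_t^{1/2}E_{t,m}\tilde\psi}\le\norm{E_{t,m}}\,\norm{\bar\theta_{t,m}^{1/2}\tilde\psi_\perp}.
\]
By (\ref{Edec}), Lemma~\ref{count} and Minkowski's inequality,
\[
\Big(\sum_t\norm{\theta_t^{1/2}E_t\tilde\psi}^2\Big)^{1/2}\le\sum_{m\ge n_0-1}C_pL_m^{\nu+1-p}\,\norm{\tilde\psi_\perp}\le\tfrac14\norm{\tilde\psi_\perp},
\]
if $p=\nu+2$ and $n_0$ is large. We fix such an $n_0$. Since $\theta_t^{1/2}=\theta_t^{1/2}\chi_t=\theta_t^{1/2}(\alpha(Q_t)-E_t)$, (\ref{theta}) gives
\[
\tfrac12\norm{\tilde\psi_\perp}^2\le\sum_t\norm{\theta_t^{1/2}\tilde\psi}^2\le2\sum_t\norm{Q_t\psi}^2+\tfrac18\norm{\tilde\psi_\perp}^2 .
\]
Together with (\ref{QH}), this proves (\ref{goal}) and (i). We may assume $\gamma\le1/2$.

For (ii), follow the path of Proposition~\ref{flow} and then interpolate linearly to $H_L$. The two ends of this segment have the same unique ground state, so the gap stays at least $\gamma$ along it.

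For (iii), the terms stabilize by property 6. By Proposition~\ref{flow}, the ground states converge to $\varphi=\varphi_0\circ\alpha$, where $\alpha$ now denotes the limiting automorphism. The equations $\varphi(h_x)=0$ and the inequality (\ref{bulk}) hold on the tori and involve only local observables, so they pass to the limit. Finally, $2\pi\sigma(\varphi)=2\pi\sigma(\varphi_0)=\pm1$. \qed

\section{Proof of Proposition \ref{flow}}\label{sec:flow}

Put $Y_\iota=[b_\iota,X]$. This is an odd polynomial in the creation operators, so it commutes with $X$. For $s\in[0,1]$ define
\[
\tilde b_\iota=e^{sX}b_\iota e^{-sX}=b_\iota-sY_\iota,\qquad H(s)=\sum_\iota\tilde b_\iota^*\tilde b_\iota .
\]

\begin{lem}
For large $n_0$, the kernel of $H(s)$ is $\mathbb Ce^{sX}\Omega$, and $H(s)$ has no spectrum in $(0,1/2)$.
\end{lem}

\begin{proof}
A vector $\psi$ is in the kernel exactly when every $b_\iota$ annihilates $e^{-sX}\psi$. We have $\{\tilde b_\iota,\tilde b_{\iota'}\}=0$ and $\{\tilde b_\iota,\tilde b_{\iota'}^*\}=\delta_{\iota\iota'}+s^2\{Y_\iota,Y_{\iota'}^*\}$. Therefore
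\begin{equation}\label{bochner}
H(s)^2=H(s)+s^2\sum_{\iota,\iota'}\tilde b_\iota^*\{Y_\iota,Y_{\iota'}^*\}\tilde b_{\iota'}+\sum_{\iota,\iota'}(\tilde b_\iota\tilde b_{\iota'})^*(\tilde b_\iota\tilde b_{\iota'}).
\end{equation}
Odd monomials with disjoint supports anticommute, and $|Z|\le C(1+\rho_x(Z))^3$. So (\ref{Xb}) gives $\sum_{\iota'}\norm{\{Y_\iota,Y_{\iota'}^*\}}\le C\delta^2$ for every $\iota$. By the Schur test, $H(s)^2\ge(1-C\delta^2)H(s)$.
\end{proof}

We have $\partial_sH(s)=\sum_xV_x(s)$, where
\[
V_x(s)=-\sum_\iota\tilde b_\iota^*[b_\iota,X_x]+\text{h.c.}
\]
The sums over $\iota$ in $H(s)$ and $V_x(s)$ do not change under a unitary change of basis of the annihilators. Choose a basis in which each element either belongs to $\A$ and has a definite charge, or involves only $c'$. The latter elements commute with $X$. Thus $V_x(s)$ is a neutral element of $\A$, and $H(s)$ is the sum of a neutral element of $\A$ and a constant operator on the second copy. The first summand is the required path. It starts at $H_{\rm ref}$ up to a constant.

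By (\ref{Xb}), $V_x(s)$ is a sum of even monomials whose coefficients, weighted by $e^{\kappa\rho_x}$, have absolute sum at most $C\delta$. In particular, $H(s)$ has an exponentially decaying interaction. This also holds in terms of the original modes, since the monomials of $X$ constructed in (\ref{Xdef}) contain at most one $b_\xi^*$.

As in \cite{MO}, let $\omega$ be an even function of integral one that decays faster than any power and has Fourier transform supported in $[-1/4,1/4]$. Let $\tau_s^u$ be the dynamics of $H(s)$, and set
\[
K_x(s)=\int dt\,\omega(t)\int_0^tdu\;\tau_s^u(V_x(s)),\qquad K(s)=\sum_xK_x(s).
\]
These are even neutral self-adjoint elements of $\A$. Between eigenvectors of $H(s)$ whose energies differ by $\Delta$ with $|\Delta|\ge1/2$, the matrix element of $K(s)$ is $i/\Delta$ times that of $\partial_sH(s)$. By first order perturbation theory, the kernel projection $\Pi(s)$ therefore satisfies $\partial_s\Pi=i[K,\Pi]$. Let $\partial_sU(s)=iK(s)U(s)$, $U(0)=1$, and $U=U(1)$. Then $U\Omega\in\mathbb C\Psi$.

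We use the Lieb--Robinson bound for even interactions in the following form \cite{NSY1,NSY2}. For an exponentially decaying interaction and an even $A$ supported in $S$, the operator $\tau^u(A)$ is within $C|S|e^{v|u|-\kappa r}\norm A$ of an even operator supported within distance $r$ of $S$. For an interaction that decays faster than any power and $|u|\le1$, the same holds with the bound $C_p|S|r^{-p}\norm A$.

Split the integral defining $K_x$ at $|t|=\kappa'r$ with a small constant $\kappa'$. The first bound shows that $\norm{K_x}\le C\delta$, and that $K_x$ is within $C_p\delta r^{-p}$ of an even operator supported within distance $r$ of $(x,0)$. The second bound then gives (\ref{Q2}). Moreover,
\[
\norm{\alpha(A)-A}\le\sup_s\sum_x\norm{[K_x(s),A]}\le C_p\,\delta\norm A\sum_x\big(1+\operatorname{dist}((x,0),S)\big)^{-p},
\]
which gives (\ref{Q1}).

The same estimates hold in terms of the original modes, and all of them are uniform in $N$. By property 6 of Lemma~\ref{pre}, each $V_x(s)$ converges as $N\to\infty$. Duhamel's formula and dominated convergence then give, in turn, the convergence of $\tau_s^u$ on local observables, of $K_x(s)$, and of $\alpha$. The limit is generated by the limiting terms $K_x(s)$. \qed

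\section{Technical Lemmas}\label{sec:tech}

This section contains the construction behind Lemma~\ref{pre}. For a block $\beta$, let $\beta^+$ be the block of the next level that contains it, and let $\hat\beta$ be the union of the $3\times3$ blocks centered at $\beta$. Color the blocks of each level periodically with nine ordered colors, so that the blocks in any $\hat\beta$ have different colors. Let $\beta_n(x)$ be the block of level $n$ containing $x$.

\subsection{Tracks and worms}

Put $\phi_{x,j,+}=c_{x,j}$ and $\phi_{x,j,-}=c_{x,j}^*$. For $\xi=(x,j,\tau)$, Lemma~\ref{band} gives
\[
a_\xi=\sum_{u\in\Z^2,\,j'}g(u,j')\,\phi_{x+u,j',\tau},\qquad |g(u,j')|=q^{(2u_1+e)^2+u_2^2}\le q^{|u|^2}.
\]
Here $g$ also depends on $j$ and $\tau$, the number $e\in\{0,\pm1\}$ depends on $j,j',\tau$, and the phase of $g$ is a power of $i$ that depends on $u$ only modulo $4$. For $n<N$, let $S_n(\xi)$ be the part of the sum with $|u|<L_n$, and put $S_N(\xi)=a_\xi$. Then $S_n(\xi)$ is supported in $\hat\beta_n(x)$, and
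\begin{equation}\label{small}
\norm{S_n(\xi)\Omega}\le\norm{a_\xi-S_n(\xi)}\le Ce^{-\kappa L_n^2}.
\end{equation}

A \emph{marker} is a pair of neutral ancillas that are filled and emptied together, so its creation operator is even. A \emph{cell} sits at a site. It has an occupancy marker, one marker for each \emph{symbol} of a fixed finite alphabet, a marker called the \emph{dead head}, and two single modes of charge $\pm1$ called the \emph{live heads}. A \emph{track} is a sequence of cells, with consecutive cells at equal or neighboring sites.

Each block $\beta$ of level $n\ge n_0$ has tracks $U_\beta$ and $C_\beta$, and also a track $D_\beta$ if $n<N$. The set $D_\beta$ in Lemma~\ref{pre} consists of the modes of this track, and is empty if there is no such track. Each cell of $U_\beta$ has an additional marker, its \emph{lane}. All these modes have level $n$. The block also has a marker called its \emph{lock}, of level $\max(n-1,n_0)$. Each $\xi$ has a \emph{root} marker of level $n_0$ at its site. Unused modes of level $n_0$ are added so that all sites look alike.

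A head moves along the tracks and leaves a trail of occupied cells. In a \emph{step}, a live head goes to the next cell, marks it as occupied and writes a symbol there. A step may have several outcomes. Each outcome has a coefficient, which is $1$ unless stated otherwise. A symbol records the preceding cell and track, the sign $\tau$, some working data, and a \emph{status}: up, shell or ball. A lock or lane \emph{taken} at a cell is filled when that cell is entered and is held until the cell is erased. In addition, a live head on $U_\beta$ holds the lane of the cell where it stands. The last cell of $U_\beta$ is an exception: it takes its own lane. The rules are as follows.

\begin{enumerate}
\item[(S1)] \emph{Start.} Let $\xi=(x,j,\tau)$ and $\beta=\beta_{n_0}(x)$. The initial state $w_\xi$ consists of the root marker of $\xi$ and the first cell of $U_\beta$, with status up and a live head of charge $\tau$. This cell takes the nine locks in $\hat\beta$.

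\item[(S2)] \emph{The track $U_\beta$.} The head copies the address of $\xi$ relative to $\beta$ from the preceding track, or from the root. If the level is less than $N$, it then passes the nine locks in $\widehat{\beta^+}$ in the order of their colors, and takes them if its status is up. The nine cells just before these locks and the last but one cell of the track are the ten \emph{gates}. A head of status shell or ball runs to the last cell and continues on $C_\beta$.

\item[(S3)] \emph{Promotion.} From the last gate of level $n$, an up head goes to the first cell of $U_{\beta^+}$. There are two outcomes: status up, with coefficient $1$, and status shell, with coefficient $-q^{L_n^2/2}$. If $n+1=N$, the first outcome is omitted.

\item[(S4)] \emph{The track $C_\beta$} of level $n$. The head chooses $\eta=(y,j',\tau)$ with $y\in\hat\beta$ and records its address. The products of the coefficients of its steps, multiplied by $\phi_\eta$ and summed over all choices, give $S_n(\xi)$ if the status is ball, and $q^{-L_{n-1}^2/2}(S_n(\xi)-S_{n-1}(\xi))$ if it is shell.

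\item[(S5)] \emph{Descent.} The head then runs through $D_{\beta_k(y)}$ for $k=n-1,\dots,n_0$. On each of these tracks it first copies the address of $\eta$. It then \emph{sweeps} the nine tracks $U_{\beta'}$ with $\beta'\subset\hat\beta_k(y)$, in the order of their colors. To sweep a track is to run beside it from its first to its last cell, taking every lane.

\item[(S6)] \emph{Discharge and erasure.} At the end of its last track, which has level $n_0$, the head becomes dead. A step of a dead head erases its cell, releases the markers taken there, and moves back. Erasing the first cell also removes the root marker and the head.

\item[(S7)] \emph{Eviction.} Suppose that the lane which a sweeping head needs next is held by an up head standing at a gate. Then the two move together, and this counts as the step of the sweeping head. The up head goes to the next cell of its own track and changes its status to ball. The sweeping head advances and takes the lane.
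\end{enumerate}

\begin{lem}\label{layout}
For large $n_0$, the tracks can be laid out with at most $C$ modes per site, so that the following hold. The tracks of a block of level $n$ stay within distance $CL_n$ of it and have at most $L_n^{9/8}$ cells. The lock of $\beta$ and the first cell of $U_\beta$ lie in $\beta$. The outcomes of a step and their coefficients are determined by the cell of the head, its symbol, and the symbol of one earlier cell of the trail at the same site (or the root marker, at level $n_0$). All coefficients have modulus at most $1$. There are at most $CL_n^C$ sequences of choices on a track $C_\beta$ of level $n$. Near any fixed site, the layout and the coefficients are independent of $N$ for large $N$.
\end{lem}

The proof is given in Appendix~\ref{app:layout}.

A \emph{worm} is a set of modes that can be reached from some $w_\xi$ by these rules, where the change of status in (S7) is allowed at any gate. It consists of a root, a trail, a head and the markers held. A worm is live or dead according to its head. We call it \emph{up} if it is live and its head has status up. Its \emph{level} $n$ is the highest level of its cells, and its \emph{block} is $\beta_n(x)$, where $x$ is the site of its root. There are at most $CL_n^C$ worms of level $n$ with a given root.

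To a worm $w$ we attach an operator $W_w$. It is $1$ if $w$ is dead, $S_n(\xi)$ if $w$ is up and of level $n$, and $\phi_\eta$ just before the discharge. For the remaining worms it is defined backwards from the discharge by
\begin{equation}\label{rec}
W_w=\sum_{w'}\lambda(w,w')\,W_{w'},
\end{equation}
where $w'$ runs over the outcomes of the step and $\lambda(w,w')$ are their coefficients. By (S3) and (S4), (\ref{rec}) also holds for up worms, except that at a promotion to level $N$ the right side lacks the term $a_\xi$. An eviction does not change $W_w$. If $w$ is live, of level $n$ and with block $\beta$, then $W_w$ is a linear combination of the $\phi_\eta$ in $\hat\beta$, and $\norm{W_w}\le CL_n^C$.

\subsection{The operators $R_t$ and $R_\xi$}

We impose the following \emph{checks} on ancilla configurations, one for each cell, marker or unused mode concerned.
\begin{itemize}
\item Each marker is completely filled or empty, and each unused mode is empty. A cell is either empty, or has its occupancy marker, exactly one symbol, and at most one head. A live head has the charge recorded in the symbol.
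\item An occupied cell names an occupied predecessor, and the rules allow its symbol to be written there. The first cell of a track $U_\beta$ of level $n_0$ is instead occupied exactly when $\beta$ contains a root marker. There is at most one such marker, and the cell has the corresponding initial symbol.
\item An occupied cell is named as predecessor by at most one cell. It carries a head exactly when it is named by none.
\item A lock or lane is filled exactly when some cell or head holds it, and it is held at most once.
\end{itemize}
Each check has range $CL_{n_0}$ and involves at most two consecutive levels. A configuration passes all checks if and only if it is a disjoint union of worms, and the decomposition is then unique. Indeed, the tracks contain no directed cycle, so every occupied cell lies on a unique path from a root to a head, and the checks say that this path was written according to the rules.

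Next we define a weight $\mu_w>0$. Put $\ell_n=L_n^{1/4}$ and $\Theta_n=L_n^{3/2}$. The \emph{cost} of a cell of level $n$ is $\Theta_n$ if it is the first cell of a track $U_\beta$, and $\ell_n$ otherwise. Set
\[
\log\mu_w=m(w)-(\text{total cost of the trail of }w).
\]
Here $m(w)=0$ for a dead worm. For a live head at the $i$-th cell of a track of level $n$,
\[
m(w)=2\ell_ni+\begin{cases}
3\Theta_n&\text{on }U_\beta\text{, status up},\\
-2\Theta_n&\text{on }U_\beta\text{, status shell or ball},\\
-\Theta_n&\text{on }C_\beta,\\
-(1000-10r)\Theta_n&\text{on }D_\beta,
\end{cases}
\]
where $r\le90$ is the number of lanes of gates taken so far on $D_\beta$. For large $n_0$ we have $2\ell_ni\le\Theta_n/4$. So for a worm of level $n$,
\begin{equation}\label{mu}
\mu_w\le e^{4\Theta_n}\ \text{ if $w$ is up},\qquad \mu_w\le e^{-\Theta_n}\ \text{ otherwise},\qquad \mu_{w_\xi}\ge e^{2\Theta_{n_0}}.
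\end{equation}
The weight of a family of worms is the product of their weights.

\begin{lem}\label{drift}
Let a step at a cell of level $n$ have an outcome with coefficient $\lambda$, and let $\mu,\mu'$ be the weights before and after it. Then $\mu/\mu'$ is determined by the cells and statuses of the heads involved, and $|\lambda|\mu/\mu'\le e^{-\ell_{n-1}}$.
\end{lem}

\begin{proof}
The first statement is clear from the definition. An erasure raises $\log\mu$ by at least $\ell_n$, and so does an ordinary step within a track. The passage from $U_\beta$ to $C_\beta$, the passage to a track $D_{\beta'}$ of level $n-1$, and the discharge raise it by at least $\Theta_n/2$. Here we use $1000\,\Theta_{n-1}<\Theta_n/30$.

A promotion with status up raises $\log\mu$ by at least $2\Theta_{n+1}-4\Theta_n\ge\Theta_{n+1}$. A promotion with status shell lowers it by at most $4\Theta_{n+1}$, but then $|\lambda|=e^{-\pi L_n^2/8}$, and $L_n^2\gg\Theta_{n+1}$ for large $n_0$. In an eviction, the sweeping worm gains $10\Theta_n+\ell_n$ and the other worm loses at most $6\Theta_n+\ell_n$.
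\end{proof}

The index set $\mathcal T$ consists of the checks and the cells. For a check $t$, let $R_t=\chi_t$ be the projection onto the configurations that fail it.

For a cell $t$, we say that the step at $t$ is \emph{enabled} in an ancilla configuration if three conditions hold: there is a head at $t$; the modes that its step has to fill are free; and every check that involves a mode changed by the step is passed, both before the step and in each outcome. In an eviction, the lane that is handed over counts as free. Let $\chi_t$ be the projection onto these configurations, and put
\[
R_t=\chi_t-M_t,\qquad M_t=\sum_{\sigma\text{ enabled}}\ \sum_{\text{outcomes }\sigma'}\lambda\,\frac{\mu}{\mu'}\,T_{\sigma\sigma'}.
\]
Here $\sigma$ runs over the configurations of the modes that enter the three conditions. The operator $T_{\sigma\sigma'}$ projects onto $\sigma'$ and undoes the step. It does so by creating and annihilating markers, and by moving each live head back with a hopping operator $f^*f'$. For a discharge, it removes the dead head and applies $f^*\phi_\eta$, where $f^*$ creates the live head. All these operators are even and neutral. Each $\sigma$ has at most $C$ outcomes, and each $\sigma'$ comes from at most $CL_{n_0}^2$ configurations $\sigma$. So Lemma~\ref{drift} gives
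\begin{equation}\label{Mb}
\norm{M_t}\le CL_{n(t)}^2e^{-\ell_{n(t)-1}}.
\end{equation}

Finally, let $A_w^*$ be the product of the creation operators of the markers and the head of $w$. It is odd if $w$ is live and even if $w$ is dead. Define
\begin{equation}\label{root}
R_\xi=A_{w_\xi}A_{w_\xi}^*\,S_{n_0}(\xi)-\mu_{w_\xi}^{-1}A_{w_\xi}.
\end{equation}

\subsection{The zero-energy vector}

The operators $F_w=A_w^*W_w$ are even and neutral. Order the worms by increasing level, with the up worms last within each level, and define
\begin{equation}\label{Psi}
\Psi=\prod_w(1+\mu_wF_w)\,\Omega ,
\end{equation}
with earlier worms to the left. By the Pauli principle, only families of disjoint worms contribute to the expansion of the product.

\begin{lem}\label{zero}
All $R_t$ and $R_\xi$ annihilate $\Psi$.
\end{lem}

\begin{proof}
We first note that $F_w$ and $F_{w'}$ commute if one of the worms is dead, or if $W_w$ and $W_{w'}$ have disjoint supports. A worm with block $\beta$ holds the nine locks in $\hat\beta$. So disjoint worms of the same level have disjoint regions $\hat\beta$, and their order in (\ref{Psi}) is irrelevant.

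The checks annihilate $\Psi$ because $\Psi$ is supported on disjoint unions of worms. Let $t$ be a cell, and consider an ancilla configuration in which the step at $t$ is enabled. The checks that the step does not affect have the same values before and after it. So either this configuration and all its outcomes fail some check, or all of them are disjoint unions of worms. In the first case the corresponding component of $R_t\Psi$ is zero. In the second case, the ratio $\mu/\mu'$ in $M_t$ accounts for the weights, and it remains to compare the ordered products of the $F_w$.

For an erasure there is nothing to compare. For a step of a live head that does not change the level of its worm, other than a discharge, the required identity is (\ref{rec}). For an eviction, it is the equality of the $W$'s before and after the step.

At a promotion from level $n$, the worm $w$ holds all the locks in $\widehat{\beta^+}$. So $F_w$ commutes with the factors of the other worms of levels $n$ and $n+1$. We move it to the position of level $n+1$ and apply (\ref{rec}). If $n+1=N$, this position is the rightmost one, and the missing term vanishes because $a_\xi\Omega=0$.

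At a discharge of a worm $w$ of level $n$, we have $W_w=\phi_\eta$, with $\eta$ at a site $y$. By (S5), $w$ holds every lane of every track $U_{\beta'}$ of level less than $n$ with $y\in\hat\beta'$. Every live worm with block $\beta'$ holds a lane of $U_{\beta'}$, namely that of its head or that of the last cell. Hence no other live worm of level at most $n$ in the family has $y$ in its region. We can therefore move $F_w$ to the far left, where it is $T_{\sigma\sigma'}$ applied to the factor of the dead worm. Thus $R_t\Psi=0$.

A disjoint union of worms that contains all the modes of $w_\xi$ contains $w_\xi$ as one of its worms. Its factor can be moved to the far left. Hence $A_{w_\xi}\Psi=\mu_{w_\xi}A_{w_\xi}A_{w_\xi}^*S_{n_0}(\xi)\Psi$, that is, $R_\xi\Psi=0$.
\end{proof}

For a live worm, let $W_w^+$ be the part of $W_w$ that is linear in the $b_\xi^*$. It belongs to $\A$, and $\norm{W_w^+}=\norm{W_w\Omega}$. For a dead worm put $W_w^+=1$.

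\begin{lem}\label{expo}
We have $\Psi=e^X\Omega$, where
\begin{equation}\label{Xdef}
X=\sum_w\mu_wA_w^*W_w^+-\sum_{w<w'\text{ live}}\mu_w\mu_{w'}\langle\Omega,W_wW_{w'}\Omega\rangle\,A_w^*A_{w'}^* .
\end{equation}
Let $X_x$ collect the terms whose last worm has its root at $x$. Then (\ref{Xb}) holds for large $n_0$.
\end{lem}

\begin{proof}
Write $F_w=F_w^++F_w^-$ with $F_w^+=A_w^*W_w^+$. Then $F_w^-\Omega=0$, and $1+\mu_wF_w=e^{\mu_wF_w}$ because $(A_w^*)^2=0$. The $F^+$'s commute with each other, and so do the $F^-$'s. For live worms,
\[
[F_w^-,F_{w'}^+]=-\langle\Omega,W_wW_{w'}\Omega\rangle A_w^*A_{w'}^* .
\]
This commutes with all the $F^\pm$ and vanishes for $w=w'$. Moving the $F^-$'s to the right gives (\ref{Xdef}).

Consider a term whose last worm has level $n$ and root at $x$. If that worm is up, (\ref{small}) and (\ref{mu}) bound the term by $CL_n^Ce^{8\Theta_n-\kappa L_n^2}$. Otherwise its weight is at most $e^{-\Theta_n}$. By our choice of order, the other worm, if there is one, is then either not up or of lower level, so its weight is at most $e^{4\Theta_{n-1}}$. In all cases the coefficient of each monomial is at most $e^{-\Theta_n/3}$.

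Let $r$ be the distance from $x$ to the mode $b_\xi$ in the monomial, or to the root of the other worm, and let $r=0$ if there is neither. Since $P$ decays exponentially, the coefficient is also at most $e^{9\Theta_n-\kappa r}$. The geometric mean of the two bounds with exponents $0.99$ and $0.01$ is at most $e^{-\Theta_n/5-\kappa r/100}$. We have $\rho_x(Z)\le CL_n+r$, and there are at most $C(L_n+r)^C$ monomials with given $n$ and $r$. Since $\Theta_n\gg L_n$, summing over $n\ge n_0$ and $r$ gives (\ref{Xb}) with a smaller $\kappa$.
\end{proof}

\subsection{Absence of deadlocks}

\begin{lem}\label{dead}
Property 5 of Lemma~\ref{pre} holds for a sufficiently large constant $K$.
\end{lem}

\begin{proof}
The argument below visits a bounded number of neighboring blocks. It takes place within distance $CL_k$ of $\beta$, and we choose $K$ larger than this constant. Suppose that the conclusion fails. Then all checks of levels $k-2,\dots,k+2$ are passed in this region, and no step at a cell of level $k$ is enabled. The occupied cells of level $k$ thus form pieces of correctly written trails. The step of a head is enabled as soon as the modes it has to fill are free.

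By assumption, the tracks $D_{\beta'}$ of level $k-1$ in the region are empty. So a dead head, a head on a track $C_{\beta'}$, or a head on the last cell of a track $U_{\beta'}$ could move, and there are no such heads of level $k$. It follows that the tracks $C_{\beta'}$ and the last cells of the tracks $U_{\beta'}$ of level $k$ are empty. It also follows that every trail on a track $D_{\beta'}$ of level $k$ ends there, in a live head that waits for a lane.

Suppose first that $\Gamma$ meets $D_\beta$. Its head waits for a lane of some track $U_{\beta'}$. A sweeping trail that holds a lane of $U_{\beta'}$ holds all the earlier ones, so at most one sweeping trail holds lanes of $U_{\beta'}$. If the wanted lane is held by such a trail, we pass to the head of that trail. This head waits either for a later lane of $U_{\beta'}$, which no sweeping trail holds, or for a lane of a track of later color. After at most nine such passages, we find a sweeping head that waits for a lane held by a live head on a track $U_{\beta''}$.

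The next cell of $U_{\beta''}$ is empty. Its lane is free, since a sweeping trail holding it would also hold the present lane. If the live head is an up head at a gate, the eviction is enabled. Otherwise its own step is enabled. Both contradict our assumption.

Suppose now that $\beta$ is exposed. Then the modes of level $k+1$ in the region are empty. So are the tracks $D_{\beta'}$ of level $k$, because they are entered from level $k+1$. Hence every trail of level $k$ ends in a live head on a track $U_{\beta'}$, and no lane is held by a sweeping trail. There is at least one such head, because $\beta$ is occupied. It can move, or be promoted, unless it is an up head waiting for a lock. That lock is held by another trail of level $k$, whose head must then be waiting for a lock of later color. This is impossible after nine repetitions.
\end{proof}

\subsection{Proof of Lemma \ref{pre}}

Property 1 follows from Lemma~\ref{layout} and the definitions of $R_t$ and $R_\xi$.

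The first part of property 2 follows from (\ref{Mb}) and from the fact that the empty configuration passes all checks and has no head. For the second part, the modes of $w_\xi$ have level $n_0$ and lie within distance $2L_{n_0}$ of the site of $\xi$. So $\Pi_xA_{w_\xi}A_{w_\xi}^*=\Pi_x$, and we apply (\ref{small}) and (\ref{mu}) to (\ref{root}).

Properties 3 and 4 are Lemmas~\ref{expo} and~\ref{zero}. Property 5 is Lemma~\ref{dead}.

For property 6, the local operators stabilize by Lemma~\ref{layout}. The worms of a fixed level with a fixed root, and their weights, are independent of $N$ for large $N$, and we order them consistently. The periodized kernels of $P$ converge. So each term of $X_x$ converges, and the bounds in the proof of Lemma~\ref{expo} give the convergence of the sum. \qed

\appendix

\section{The Chern band}

\begin{lem}\label{band}
The symbol $\hat G$ of (\ref{G}) is real analytic and positive semidefinite, and it has rank one everywhere. Its range has Chern number $\pm1$. Let
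\[
G^\perp=\begin{pmatrix}G_{11}&-G_{01}\\-G_{10}&G_{00}\end{pmatrix},
\]
and let $k$ be the convolution operator with symbol $1/\operatorname{tr}\hat G$. Then $P=kG$ and $1-P=kG^\perp$, and $k$ and $P$ have exponentially decaying kernels.
\end{lem}

\begin{proof}
For $p\in\mathbb R^2$ and $j=0,1$, put
\[
v_j(p)=\sum_{l\in\Z}e^{-2\pi(l+j/2+p_2)^2}e^{2\pi ilp_1}.
\]
In the product $v_j\overline{v_{j'}}$, set $u_1=l-l'$ and $D=u_1+(j-j')/2$. This gives
\[
v_j\overline{v_{j'}}=\sum_{u_1}e^{-\pi D^2}e^{2\pi iu_1p_1}\sum_{l'}e^{-4\pi(l'+p_2+j'/2+D/2)^2}.
\]
Poisson summation in $l'$ turns the right side into $\frac12\sum_uG_{jj'}(u)e^{2\pi iu\cdot p}$. Hence $\hat G=2vv^*$.

We have $v_0(p)=e^{-2\pi p_2^2}\vartheta(p_1+2ip_2;2i)$, with Jacobi's theta function $\vartheta$. So $v_0$ vanishes only on $(\frac12,\frac12)+\Z^2$. Since $v_1(p)=v_0(p_1,p_2+\frac12)$, the vector $v$ never vanishes. It is periodic in $p_1$ and satisfies $v(p_1,p_2+1)=e^{-2\pi ip_1}v(p)$, so the line bundle that it spans has Chern number $\pm1$.

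The symbol of $G^\perp$ is $\operatorname{tr}\hat G-\hat G$, which gives the two identities. The decay follows because $\operatorname{tr}\hat G$ is analytic and strictly positive.
\end{proof}

\section{Layout of the tracks}\label{app:layout}

\begin{proof}[Proof of Lemma~\ref{layout}]
\emph{Computations.} An address relative to a block of level $n$ has $O(n)$ bits. On a track $C_\beta$ of level $n<N$, the head freely chooses $j'$ and the signs and binary digits of $u$. From these bits and the address of $\xi$, a Boolean circuit of size $n^C$ and bounded fan-out computes four things: the address of $\eta=(x+u,j',\tau)$; whether the choice is admissible; the phase of $g(u,j')$; and the binary digits of the exponent of $q$ in $g(u,j')$.

A choice is admissible if $u$ is in the required range and no coordinate is written as $-0$. For status shell, the range is $L_{n-1}\le|u|<L_n$, and the exponent is lowered by $L_{n-1}^2/2$, which leaves it non-negative. The head then collects, one per step, a factor $0$ if the choice is inadmissible, the phase, and a factor $q^{2^i}$ for each non-zero digit $i$ of the exponent. This realizes (S4).

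To copy an address, a track visits the bits of each of its boundedly many possible predecessors. It reads only those of the actual predecessor, which is recorded in its symbols.

\emph{Geometry.} Assign a \emph{node} to each bit of these computations, to each lock, and to each junction between tracks. A block of level $n$ needs at most $n^C$ nodes. It contains $L_n/2^{n+1}$ rows whose coordinate is an odd multiple of $2^n$, and as many such columns. For large $n_0$, we can therefore give its nodes distinct rows and distinct columns of this kind, in the same way for all blocks of that level.

A track travels from one node to another along the row of the first and the column of the second. It carries the bits it needs in its symbols, and it leaves each computed bit in the cell that it writes at the corresponding node. A sweep follows the sites of the track that is swept. The tracks $U_{\beta'}$ with $\beta'\subset\beta$ have their last gates at the node where $U_\beta$ begins. The tracks $D_{\beta'}$ with $\beta'\subset\beta$ begin at a common node. The track $D_\beta$ ends there, and the nine tracks $C_{\beta''}$ with $\beta''\subset\hat\beta$ pass through it after their computations. A head leaves $C_{\beta''}$ at whichever of these nodes it needs.

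Each node is visited a bounded number of times. Consecutive nodes have levels differing by at most one and are at distance $O(L_n)$. Each row or column contains nodes of only one level $n$, and only boundedly many in any segment of length $O(L_n)$. So each site is visited a bounded number of times. A track has at most $Cn^CL_n\le L_n^{9/8}$ cells.

\emph{The top level.} At level $N$ only the status shell occurs, and the coefficient of $\phi_{x+v,j',\tau}$ is a sum over all $u\equiv v$ modulo $L$ with $|u|\ge L_{N-1}$. This range is the disjoint union of $\{|u_1|\ge L_{N-1}\}$ and $\{|u_1|<L_{N-1},\ |u_2|\ge L_{N-1}\}$. The head first chooses $j'$ and one of these two sets. Since $4$ divides $L$, the sum over either set is a phase depending on $v$ modulo $4$ times a product $T_1(v_1)T_2(v_2)$. Including the factor $q^{-L_{N-1}^2/2}$, we can normalize so that $|T_1|,|T_2|\le1$.

To choose $v_1$ with coefficient $T_1(v_1)$, the track runs once along a whole row of the torus. The head may switch a flag at any one cell. If it does so in column $v_1$, it collects the factor $T_1(v_1)$, and if it never does, it collects $0$. The track then runs along this row $O(N)$ more times in the following way. Each pass uses the next row, copies the flag from the previous pass, picks up one binary digit of $v_1$ at the cell where the flag switches, and delivers that digit to a node. Here the earlier cell that is read lies at a neighboring site instead of the same site, which changes nothing in Section~\ref{sec:tech}. The same is done for $v_2$, and a circuit then computes $\eta$ and the phase.

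These strips add a bounded number of cells per site and $O(NL)$ cells per track. We place them at distance at least $L/4$ from the row through the origin. All other cells of level $n$ lie on rows or columns whose coordinate is an odd multiple of $2^{n-1}$, $2^n$ or $2^{n+1}$. A fixed neighborhood of a site therefore meets only finitely many levels, and its layout is independent of $N$ for large $N$.
\end{proof}

\end{document}
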